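\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A fully nonlinear Bernstein problem with free boundary]{The Bernstein problem for fully nonlinear equations with free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every uniformly elliptic fully nonlinear operator, a solution of the one-phase problem in $\R^3$ whose free boundary is an entire graph is linear. This fails in $\R^4$, even for a convex operator. In the absence of an energy, the proof rests on the topology of the nodal sets of directional derivatives.
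\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$, $\phi\in C^1(\R^{n-1})$ and
$$\Omega:=\{(x',x_n)\in\R^n:\ x_n>\phi(x')\}.$$
We study the overdetermined problem
\begin{equation}\label{pb}
\begin{cases}
F(D^2u)=0,\quad u>0&\text{in }\Omega,\\
u=0,\quad |\nabla u|=1&\text{on }\p\Omega.
\end{cases}
\end{equation}
Here $F$ is uniformly elliptic, $F(0)=0$, and the equation is understood in the viscosity sense \cite{CC}. We determine the dimensions in which \eqref{pb} forces $\Omega$ to be a half-space.

\begin{thm}\label{main}
Let $n\le3$ and let $u\in C^1(\overline\Omega)$ solve \eqref{pb}. Then $u$ and $\phi$ are affine.
\end{thm}

\begin{thm}\label{example}
Let $n\ge4$. There is a convex, positively $1$-homogeneous, uniformly elliptic $F$ for which \eqref{pb} has a solution $u\in C^2(\Omega)\cap C^1(\overline\Omega)$ with $\phi$ not affine.
\end{thm}

In Theorem \ref{main} the operator need not be convex, differentiable, homogeneous or rotation invariant. No growth or monotonicity is required of $u$ or $\phi$.

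For the Laplacian, \eqref{pb} is the Bernoulli problem of \cite{AC}, which describes an ideal fluid bounded by a free surface at constant pressure. De Silva and Valdinoci \cite{DV} considered a fully nonlinear jet confined between two graphs in the plane. They proved that it is a straight strip, and asked what happens in higher dimensions. Problem \eqref{pb} is the corresponding model for a jet of infinite depth, and our theorems answer the same question for it.

When $F=\Delta$, the planar case goes back to \cite{HHP}. Engelstein, Fern\'andez-Real and Yu \cite{EFY} proved rigidity in $\R^n$ whenever minimizing cones in $\R^{n-1}$ are flat. This gives $n\le5$ by \cite{CJK,JS}, and $n\le7$ by the recent preprint \cite{O}; see also \cite{CFFS} for stable and monotone solutions. These higher dimensional results depend on the energy, through its monotonicity formula or its second variation. For fully nonlinear operators there is a regularity theory for flat and for Lipschitz free boundaries \cite{W,F,DFS,CV}, but to our knowledge no rigidity theorem for \eqref{pb} in $\R^3$ was available without such a hypothesis. The threshold that we find is one less than the threshold for anisotropic minimal graphs, due to Simon \cite{S1} and to Mooney and Yang \cite{MY}.

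To prove Theorem \ref{main} we first show, in the spirit of De Giorgi's splitting argument \cite{DG}, that a nonlinear solution has a nonlinear limit $v$ depending on two variables. Without a monotonicity formula $v$ need not be homogeneous, and its zero set might have components at all scales. Two facts rule this out. The first is a substitute for stability: all nodal domains of the directional derivatives of $v$ are unbounded (Proposition \ref{unbounded}). The second is that their number is finite and cannot decrease under blow-down. If $v$ is one of its own blow-downs, every nodal domain must then join the origin to infinity. In the plane this is incompatible with the branching of the map $\nabla v$.

Section 2 collects the tools. Section 3 contains the reduction to two variables, and Section 4 the analysis of the zero set and of the nodal domains. Theorem \ref{main} is proved in Section 5. In Section 6 we build the barriers for Theorem \ref{example}, which is proved in Section 7.

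We end with a remark on the scope of the paper. We treat one free boundary only, and we make no claim about the two-boundary problem of \cite{DV} in higher dimensions.

\section{Main tools}

\subsection{Viscosity solutions.}
For a continuous $v\ge0$ we write $\Omega(v)=\{v>0\}$ and $\Gamma(v)=\p\Omega(v)$. Let $x_0\in\Gamma(v)$, and consider $\psi\in C^2$ with $\psi(x_0)=0\ne\nabla\psi(x_0)$. We call $v$ a \emph{subsolution} if $F(D^2v)\ge0$ in $\Omega(v)$ and, for all such $x_0$ and $\psi$, $v\le\psi^+$ near $x_0$ implies $|\nabla\psi(x_0)|\ge1$. Reversing the three inequalities defines \emph{supersolutions}, and a \emph{solution} is both. A solution in $\R^n$ with $\Gamma(v)\neq\emptyset$ is \emph{entire}. It is \emph{flat} if $v=(x\cdot\nu-a)^+$ with $|\nu|=1$.

A \emph{rescaling} $v(X+rx)/r$ solves the problem for the operator $rF(\cdot/r)$, which has the same ellipticity constants. These operators form a precompact family, so we let the operator vary, and we pass to subsequences, without further mention. Supersolutions are stable under locally uniform limits. So are subsolutions which satisfy, with a fixed $c>0$, the nondegeneracy condition
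\begin{equation}\label{nondeg}
\sup_{B_r(x)}v\ge cr\qquad\text{for }x\in\supp v.
\end{equation}

Let $\cP$ be the class of functions with $\cM^-(D^2h)\le0\le\cM^+(D^2h)$, where $\cM^\pm$ are the Pucci operators. It contains the differences of solutions of $F=0$, hence their directional derivatives. We use freely the Harnack inequality and the Hopf Lemma in $\cP$, and the interior $C^{1,\alpha}$ estimate for $F=0$ \cite{CC}. Constants depending only on $n$ and the ellipticity are called universal.

The next statement is the one-phase case of \cite[Theorems 1.1 and 1.2]{DFS}, together with the $C^{1,\alpha}$ estimate up to a $C^{1,\alpha}$ boundary \cite{LZ}.

\begin{thm}\label{flatness}
Let $v$ be a $1$-Lipschitz solution in $B_1$.
\begin{itemize}
\item[$(i)$] There are universal $\bar\eps,\alpha>0$ with the following property. If $$(x\cdot\nu-\bar\eps)^+\le v\le(x\cdot\nu+\bar\eps)^+,\qquad|\nu|=1,$$ then in $B_{1/2}$ the set $\Gamma(v)$ is a $C^{1,\alpha}$ graph and $v\in C^{1,\alpha}(\supp v)$, with universal bounds.
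\item[$(ii)$] If $F$ is positively $1$-homogeneous and $\Gamma(v)$ is a Lipschitz graph, then $\Gamma(v)$ and $v|_{\supp v}$ are locally $C^{1,\alpha}$, for some $\alpha>0$.
\end{itemize}
\end{thm}

A free boundary point is \emph{regular} if $\Gamma(v)$ and $v|_{\supp v}$ are $C^{1,\alpha}$ near it. By $(i)$, regularity near a point is inherited by the terms of a convergent sequence of $1$-Lipschitz solutions satisfying \eqref{nondeg}. Applying $(i)$ in large balls, we also see that such a solution in $\R^n$ is flat as soon as one of its blow-downs is.

\subsection{Two estimates.}

\begin{lem}\label{lip}
Let $v$ be a supersolution in $\R^n$, with $\Gamma(v)\ne\emptyset$ and $F(D^2v)=0$ in $\Omega(v)$. Then $|\nabla v|\le1$.
\end{lem}

\begin{proof}
As in \cite[Lemma 4.1]{DV}, the Harnack inequality and a radial barrier at the nearest free boundary point give $v\le C\dist(\cdot,\Gamma(v))$. Hence $L:=\sup|\nabla v|<\infty$. Rescale $v$ at a maximizing sequence, by the distance to $\Gamma(v)$. The limit $w$ is a supersolution with $|\nabla w|\le L$, and $w_e=L$ at a point of $\Omega(w)$ for some unit vector $e$. By the strong maximum principle $\nabla w=Le$ in a component of $\Omega(w)$, which is therefore a half-space. The free boundary condition gives $L\le1$.
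\end{proof}

Suppose that $\Gamma(v)$ and $v|_{\supp v}$ are $C^1$ in $B_1$, that $0\in\Gamma(v)$, and that $\nabla v$ has oscillation at most $\eps_0$ on $\supp v\cap B_1$. Then $v$ is monotone in all directions $\xi$ with $\xi\cdot\nabla v(0)>\eps_0|\xi|$. We fix $\eps_0\le10^{-3}$ so small that the hypothesis of Theorem \ref{flatness}$(i)$ holds in this situation.

\begin{lem}\label{harnack}
Let $v$ be an entire solution and $X\in\supp v$. Assume that in $B_r(X)$ both $\Gamma(v)$ and $v|_{\supp v}$ are $C^1$, and $\nabla v$ has oscillation at most $\eps_0$ on $\supp v$. Then there is a point $Y$ with $B_{cr}(Y)\subset\Omega(v)\cap B_r(X)$ such that
$$h(Y)\le Ch(X)$$
whenever $h\ge0$ in $B_r(X)$, and $h$ is either a directional derivative of $v$ or the difference $\tilde v-v$ with an entire solution $\tilde v$ for the same operator. The constants are universal.
\end{lem}

\begin{proof}
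It suffices to treat $h=\tilde v-v$; derivatives are then obtained from difference quotients in $B_{r/2}(X)$. Let $r=1$. If $\dist(X,\Gamma(v))\ge1/100$ take $Y=X$. Otherwise let $X_0\in\Gamma(v)$ be a point nearest to $X$ and $Y=X_0+\nabla v(X_0)/10$. Then $|X-Y|\le1/10$, $B_{1/15}(Y)\subset\Omega(v)$, and
\begin{equation}\label{star}
(Y-x)\cdot\nabla v(x)>0\qquad\text{on }\Gamma(v)\cap B_{1/5}(Y).
\end{equation}
Let $\psi=|x-Y|^{-p}-5^p$, with $p$ so large that $\cM^-(D^2\psi)>0$. Assume $h(Y)>0$. By the Harnack inequality $h\ge\sigma\psi$ on $\p B_{1/20}(Y)$, with $\sigma=ch(Y)$. A negative minimum of $h-\sigma\psi$ on $\supp v\cap\{1/20\le|x-Y|\le1/5\}$ can thus occur only at a point of $\Gamma(v)$. Moving from there in the direction $\nabla v$, the function $v$ grows at rate $1$, while $\tilde v$ is $1$-Lipschitz and $\psi$ grows at a positive rate by \eqref{star}. This contradicts minimality. Hence $h\ge\sigma\psi$ in the annulus, and $h(X)\ge ch(Y)$.
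\end{proof}

\subsection{Sliding method.}
We write $v\prec w$ on a set $E$ if $v<w$ on $E\cap\supp v$. A \emph{strict barrier} is a function $\psi^+$, with $\psi$ smooth, $F(D^2\psi)<0$ and $0<|\nabla\psi|<1$ on $\{\psi\ge0\}$. An example, for $p$ large and $c$ small, is
\begin{equation}\label{radial}
c\,(2^p-|x|^{-p})^+.
\end{equation}
The following lemma uses Caffarelli's sup-convolutions \cite{CS}.

\begin{lem}\label{slide}
Let $D$ be bounded and open, and let $v_s,w_s\ge0$, $s\in[0,1]$, be jointly continuous near $\overline D$, with $\{(x,s):x\in\supp v_s\}$ closed. Assume that the $v_s$ are subsolutions, and that one of the following holds:
\begin{itemize}
\item[$(a)$] the $w_s$ are strict barriers;
\item[$(b)$] $F$ is positively $1$-homogeneous and the $w_s$ are $1$-Lipschitz supersolutions.
\end{itemize}
If $v_0\prec w_0$ on $\overline D$ and $v_s\prec w_s$ on $\p D$ for all $s$, then $v_1\prec w_1$ on $\overline D$.
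\end{lem}

\begin{proof}
In case $(a)$ a first contact contradicts the definition of subsolution. In case $(b)$, the ordering hypotheses remain true for $\tilde v_s(x):=(1+\kappa)\sup_{B_\kappa(x)}v_s$ if $\kappa$ is small. Suppose that at a first value of $s$ we have $\tilde v_s\le w_s$, with equality at some $x_0\in D\cap\supp\tilde v_s$.

If $w_s(x_0)>0$, the strong maximum principle gives $\tilde v_s=w_s$ in a component of $\Omega(\tilde v_s)\cap D$. This component cannot reach $\p D$, so $\tilde v_s$ vanishes on its boundary, contrary to the maximum principle. If $w_s(x_0)=0$, there is $x_1\in\Gamma(v_s)$ with $|x_1-x_0|=\kappa$. Since $w_s\le|x-x_0|$, near $x_1$ we have $(1+\kappa)v_s\le(|x-x_0|-\kappa)^+$. This is impossible for a subsolution.
\end{proof}

\section{Reduction to the plane}

In Sections 3--5, $u\in C^1(\overline\Omega)$ is a solution of \eqref{pb}, extended by zero, which we assume is \emph{not flat}. Constants may depend on $u$. In this section $n$ is arbitrary.

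\begin{lem}\label{basic}
We have $u_n>0$ and $c\,d\le u\le d$ in $\Omega$, where $d=\dist(\cdot,\Gamma(u))$.
\end{lem}

\begin{proof}
Suppose that $\inf u_n=-m<0$, and rescale $u$ by $d$ at a minimizing sequence. The rescalings are positive in the half-cylinder $B_1+[0,\infty)e_n$. So their limit $w\ge0$ solves the equation there, and $w_n\equiv-m$ by the strong maximum principle, which is absurd. Thus $u_n\ge0$, and then $u_n>0$.

The translates $u(\cdot-se_n)\le u$ vanish on any given ball for large $s$. Sliding them below rescalings of \eqref{radial} gives \eqref{nondeg}. The Harnack inequality and Lemma \ref{lip} conclude the proof.
\end{proof}

Let $\cS$ be the set of nonzero locally uniform limits of rescalings of $u$. It is closed under rescalings and nonzero limits. Every $v\in\cS$ is an entire solution, with $v_n\ge0$ and $c\,d\le v\le d$ in $\Omega(v)$; here and below $d$ is the distance to the relevant free boundary.

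We recall a standard consequence of these bounds. Given $Y\in\Omega(v)$, there is $Y'\in B_{(1-c)d(Y)}(Y)$ with $v(Y')\ge(1+c)v(Y)$, for a smaller $c$. Otherwise the Harnack inequality for $(1+c)v(Y)-v$ would contradict the decay of $v$ towards the nearest free boundary point. Iterating, for $R\ge v(Y)$ we obtain a chain of balls in $\Omega(v)\cap B_{CR}(Y)$ from $Y$ to a point $Y_R$ such that
\begin{equation}\label{chain}
v(Y_R)\ge R,\qquad \Big(\frac{h(Y_R)}{h(Y)}\Big)^{\pm1}\le C\Big(\frac R{v(Y)}\Big)^N
\end{equation}
for some fixed $N$ and every positive $h\in\cP$ in $\Omega(v)$.

\begin{lem}\label{affine}
If $v\in\cS$ is affine in one component of $\Omega(v)$, then $v$ is flat.
\end{lem}

\begin{proof}
After a translation the component is $H=\{x\cdot\nu>0\}$, and $v=a\,x\cdot\nu$ there. Let $b=\sup_{-H}v/|x\cdot\nu|\le1$. If $b=0$, the free boundary condition gives $a=1$ and we are done.

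Suppose $b>0$. Rescaling at a maximizing sequence and using the strong maximum principle, we find that
$$w=a(x\cdot\nu)^++b(x\cdot\nu)^-\in\cS.$$
Let $u_k\to w$ be rescalings of $u$, and choose $s_k>0$ with $u_k(s_ke_n)=1$. The limit $w'\in\cS$ of $u_k(\cdot+s_ke_n)$ satisfies $w'\ge w$ and $w'(0)=1$. Let $x_0\in\p H$ be a zero of $w'$ nearest to $0$. Then $w'\ge c|x-x_0|$ on the segment $[0,x_0]\subset\p H$.

Assume that $w'\ge m\,x\cdot\nu$ in $H\cap B_r(x_0)$, with $0\le m\le1$ and $r\le|x_0|$. The difference belongs to $\cP$. Being Lipschitz, it is at least $cr$ at some point at distance $cr$ from the boundary of this half-ball. By the Harnack inequality and the Hopf Lemma, $w'\ge(m+c')\,x\cdot\nu$ in $H\cap B_{r/2}(x_0)$, with $c'$ independent of $m$ and $r$. Starting from $m=0$, after finitely many steps we contradict $w'\le|x-x_0|$.
\end{proof}

For $X\in\overline\Omega$, let $\rho(X)$ be the supremum of the radii $r$ such that $\nabla u$ has oscillation at most $\eps_0$ on $\overline\Omega\cap B_r(X)$. This function is positive because $u\in C^1(\overline\Omega)$, and finite because $u$ is not flat. It is $1$-Lipschitz, and $\rho\ge c\,d$ by interior estimates. Thus, for any points $X_k\in\Omega$, the rescalings of $u$ at $X_k$ by $\rho(X_k)$ have a limit in $\cS$. By Theorem \ref{flatness}$(i)$ this limit is not flat.

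We measure the slope of the level sets of $u$ by
$$Q:=|\nabla u|/u_n.$$
For the Laplacian, a local bound for this slope was obtained in \cite{DJ}.

\begin{lem}\label{improve}
For every $X\in\Omega$ there is $X'\in\Omega\cap B_{C\rho(X)}(X)$ with $Q(X')\ge(1+c)Q(X)$.
\end{lem}

\begin{proof}
Otherwise there are points $X_k$ with $Q\le(1+1/k)Q(X_k)$ in $\Omega\cap B_{k\rho(X_k)}(X_k)$. Let $u_k\to v$ be the corresponding rescalings, and let $\xi_k\to\xi$ be the direction of $\nabla u(X_k)$. In $\Omega(u_k)\cap B_k$,
$$h_k:=(1+1/k)Q(X_k)\,\p_nu_k-\p_{\xi_k}u_k\ \ge\ |\nabla u_k|-\p_{\xi_k}u_k\ \ge0,$$
and $h_k(0)\le1/k$. By Lemma \ref{harnack} and the Harnack inequality, $h_k\to0$ in a component of $\Omega(v)$. There $v_\xi=|\nabla v|$, so $v$ is locally a function of one variable, hence affine. By Lemma \ref{affine} $v$ is flat, a contradiction.
\end{proof}

\begin{cor}\label{cylinder}
There is a non-flat element of $\cS$ which is independent of $x_n$.
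\end{cor}

\begin{proof}
By Lemma \ref{improve} $Q$ is unbounded, so $u_n(X_k)\to0$ for some $X_k$. Let $v$ be the limit of the rescalings by $\rho(X_k)$. By Lemma \ref{harnack}, $v_n\equiv0$ in a component $D$ of $\Omega(v)$, which is then a union of vertical lines. The function $\lim_{s\to\infty}v(\cdot-se_n)\in\cS$ is independent of $x_n$ and equals $v$ in $D$. It is not flat, since otherwise $v$ would be flat by Lemma \ref{affine}.
\end{proof}

For $n=2$ this already contradicts Lemma \ref{affine}. From now on $n=3$, and $\cC\neq\emptyset$ is the set of non-flat elements of $\cS$ which are independent of $x_3$. We regard them as functions in $\R^2$. Blow-downs of elements of $\cC$ belong to $\cC$.

\section{Nodal set analysis}

We first describe the zero set. For the Laplacian, the convexity in Step 2 below is familiar; see \cite{T}.

\begin{lem}\label{loops}
Let $v\in\cC$. Every disc is surrounded by a closed curve in $\Omega(v)$. In particular $\Omega(v)$ is connected.
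\end{lem}

\begin{proof}
Let $Z=\{v=0\}$.

\emph{Step 1. If $D$ is a union of components of $\Omega(v)\cap B_r(x_0)$ and $x_0\in\p D$, then $D$ does not lie on one side of a line through $x_0$.}

Suppose that $x_0=0$ and $D\subset\{x_2>0\}$. The function $w=v\mathbf 1_D$ is $1$-Lipschitz in $B_r$, so $w\le x_2^+$. If equality holds at a point of $D$, then $v_2=1$ there, and $v$ is affine in a component of $\Omega(v)$. This is excluded by Lemma \ref{affine}. Hence $w\le(1-\kappa)x_2^+$ near $0$ for some $\kappa>0$, by the Hopf Lemma.

A blow-up $w_0$ of $w$ is nonzero by \eqref{chain}, so $b:=\sup_{x_2>0}w_0/x_2\in(0,1)$. Rescaling $w_0$ at a maximizing sequence we obtain $bx_2^+$, by the strong maximum principle. The same limits applied to $v$ give an element of $\cS$ which equals $bx_2$ in $\{x_2>0\}$. This contradicts Lemma \ref{affine}.

\emph{Step 2. If $a,b$ belong to a compact connected set $Z_0\subset Z$, then $[a,b]\subset Z$.}

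Suppose that $x\in[a,b]\cap\Omega(v)$, and let $\ell$ be the line through $a$ and $b$. Consider the two components of $\Omega(v)\setminus\ell$ adjacent to $x$. If both were unbounded, a crosscut of a large disc, contained in $\Omega(v)$ and crossing $\ell$ only at $x$, would disconnect $Z_0$. So one of them is bounded. Its boundary point farthest from $\ell$ contradicts Step 1.

\emph{Step 3. The set $Z$ contains no ray.}

Otherwise let $E\subset Z$ be a maximal closed convex set containing a ray. By Step 2, $\p E\subset\Gamma(v)$. The boundary of the recession cone of $E$ contains a ray, and by \eqref{nondeg} this ray lies in the free boundary of any blow-down of $v$. This contradicts Step 1 for the blow-down.

By Steps 2 and 3, for each $R$ there is $R'$ such that no compact connected subset of $Z$ joins $\p B_R$ to $\p B_{R'}$. So the annulus between them contains a closed curve in $\Omega(v)$ which surrounds $B_R$. Finally, the components of $\Omega(v)$ are unbounded, so any two of them meet one such curve.
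\end{proof}

For a unit vector $e\in\R^2$, the \emph{nodal domains} of $v_e$ are the components of $\{x\in\Omega(v):v_e(x)\ne0\}$.

\begin{prop}\label{unbounded}
If $v\in\cC$, then every nodal domain of $v_e$ is unbounded.
\end{prop}

\begin{proof}
Let $u_k\to v$ be rescalings of $u$, and let $\rho_k$ be the corresponding rescalings of $\rho$. They are locally bounded, uniformly in $k$, because $v$ is not flat. Fix $y_0\in\Omega(v)$ and set
$$g_k:=\p_3u_k/\p_3u_k(y_0,0).$$
Since $\Omega(v)$ is connected, $g_k$ converges locally uniformly in $\Omega(v)\times\R$ to a positive $g\in\cP$. Let $G(t)=g(y_0,t)$. For $y$ in a compact subset of $\Omega(v)$, $g(y,t)$ is comparable to $G(t)$, uniformly in $t$. Moreover
\begin{equation}\label{poly}
G(t)\ge c(1+|t|)^{-2N}.
\end{equation}
To see this, use \eqref{chain} at heights $0$ and $t$ to reach a point where $v\ge1+|t|$, and apply the Harnack inequality along the vertical segment over that point.

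\emph{Step 1. There is $s>0$ such that, for every $L$ and all large $k$,}
\begin{equation}\label{decay}
g_k\ge c_L\,\rho_k^N,\qquad |\nabla u_k|/g_k\le C_L\,\rho_k^s\qquad\text{in }\Omega(u_k)\cap B_L.
\end{equation}

The first bound follows from Lemma \ref{harnack} at scale $\rho_k$ and from \eqref{chain}. For the second, let $A=\rho_k^{-s}|\nabla u_k|/g_k$. In Lemma \ref{improve} we have $\rho(X')\le(1+C)\rho(X)$. So, if $s$ is small, any $X_0\in\Omega(u_k)\cap B_L$ starts a sequence with
$$|X_{i+1}-X_i|\le C\rho_k(X_i),\qquad A(X_{i+1})\ge(1+c/2)A(X_i).$$
As long as $X_i\in B_{L+1}$, the first bound gives $\rho_k(X_i)^{N+s}\le C_L/A(X_i)$. If $A(X_0)$ is large enough, the sequence therefore never leaves $B_{L+1}$, and $\rho_k(X_i)\to0$. This is impossible, since $\rho_k$ is positive and continuous on $\supp u_k$. Hence \eqref{decay} holds.

The translates $u_k(\cdot+te_3)$ have the same limit $v$. So \eqref{decay} also holds in $B_L(te_3)$ for $g_k/G(t)$, with constants independent of $t$, when $k$ is large depending on $t$.

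\emph{Step 2. Choice of an almost maximal point.}

Let $U$ be a bounded nodal domain; we may assume $v_e>0$ in $U$. Let $m(t)$ be the largest value of
$$\limsup_{k\to\infty}\frac{\p_eu_k}{g_k}(X_k)$$
among sequences $X_k\in\Omega(u_k)$ whose distance to $\overline U\times\{t\}$ tends to zero. By Step 1, $c\le m(t)G(t)\le C$. Then by \eqref{poly} $m$ grows at most polynomially, so for every $j\ge1$ there is $t_j$ with
$$m(t)\le(1+1/j)\,m_j\quad\text{for }|t-t_j|\le1,\qquad m_j:=m(t_j).$$
Indeed, otherwise $m$ would grow exponentially along a sequence with steps at most one.

Fix $j$ and let $X_k\to(x_j,t_j)$ realize $m_j$. In what follows the constants do not depend on $j$. The second bound in \eqref{decay} gives $\rho_k(X_k)\ge c$, and the first one then gives $\p_eu_k(X_k)\ge c$. By Theorem \ref{flatness}$(i)$, or by interior estimates, the $u_k$ are uniformly $C^{1,\alpha}$ up to the free boundary in a ball of fixed radius around $X_k$. Consequently there is $r_0\in(0,1/2)$ such that $\Omega(v)\cap B_{2r_0}(x_j)$ lies in a connected subset of $\{v_e>0\}$. Since $x_j\in\overline U$, it lies in $U$.

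\emph{Step 3. Conclusion.}

By the choice of $t_j$, for large $k$ the directional derivative
$$h_k:=(1+2/j)\,m_j\,g_k-\p_eu_k$$
is nonnegative in $\Omega(u_k)\cap B_{r_0}(X_k)$, and $h_k(X_k)\le3/j$. Its limit $h\in\cP$ is nonnegative in $U\times(t_j-1,t_j+1)$. By Lemma \ref{harnack}, $h\le C/j$ at a point at distance at least $cr_0$ from the boundary of this set. Since $U$ is bounded and connected, $h(y,t_j)\le C_y/j$ for each $y\in U$.

As $\Omega(v)$ is connected and unbounded, there is a closed disc $B\subset\Omega(v)$ centered at a point of $\p U$. On $B$ we have $m_jg(\cdot,t_j)\ge c_B>0$. Letting $j\to\infty$ we obtain $v_e\ge c_B$ in $U\cap B$. But $v_e$ vanishes at the center of $B$, a contradiction.
\end{proof}

\section{Topological arguments and proof of Theorem \ref{main}}

Let $v\in\cC$. By Nirenberg's theorem \cite{N}, $v$ is $C^2$ in $\Omega(v)$, and the equation gives $|D^2v|^2\le-C\det D^2v$. So $\nabla v$ is quasiregular up to a reflection. It is not constant, by Lemma \ref{affine}. Hence it is open and discrete, and $|\nabla v|<1$. Near any point $b$ it has the form $\nabla v(b)+\zeta^m$ in a topological chart $\zeta$; we call $b$ a \emph{branch point} if $m\ge2$. Paths have maximal lifts, and a maximal lift which is not defined on the whole path leaves every compact subset of $\Omega(v)$. For these facts see \cite{R}.

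\begin{lem}\label{lift}
Let $v\in\cC$.
\begin{itemize}
\item[$(i)$] For $\kappa>0$ there is $c_\kappa>0$, independent of $v$, with the following property. If $|\nabla v(x)|\le1-\kappa$, every path from $x$ along which $|\nabla v-\nabla v(x)|\le c_\kappa$ stays in $B_{d(x)/2}(x)$.
\item[$(ii)$] Every path in the open unit disc starting at $\nabla v(x)$ lifts to a path starting at $x$.
\item[$(iii)$] The map $\nabla v$ has a branch point.
\end{itemize}
\end{lem}

\begin{proof}
If $(i)$ fails, rescaling by $d(x)$ gives an element of $\cS$, independent of $x_3$, whose gradient is a constant of length at most $1-\kappa$ on a nontrivial continuum. By discreteness the gradient is constant in a whole component, against Lemma \ref{affine}. By $(i)$, the tail of a maximal lift stays in a compact subset of $\Omega(v)$, which proves $(ii)$. If there were no branch points, $\nabla v$ would be a covering of the disc by $(ii)$. Then $\Omega(v)$ would be simply connected, contrary to Lemma \ref{loops}.
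\end{proof}

The blow-downs at the origin of a fixed element of $\cC$ form a compact subset of $\cC$, invariant under the dilations $v\mapsto v(R\,\cdot)/R$. Let $\cC_0$ be a minimal nonempty compact invariant subset. Every $v\in\cC_0$ vanishes at $0$. By minimality it is recurrent:
\begin{equation}\label{recurrent}
v(R_j\,\cdot)/R_j\to v\qquad\text{for some }R_j\to\infty.
\end{equation}

\begin{lem}\label{fat}
There are $\delta,c>0$ with the following property. Let $v\in\cC_0$, and suppose that a path in a nodal domain $U$ of $v_e$ joins $\p B_R$ to $\p B_{R/\delta}$ within the closed annulus between them. Then the component of $U\setminus\overline B_{R/4}$ containing the path also contains a disc of radius $cR$, included in $B_{2R/\delta}$, on which $|v_e|\ge c$.
\end{lem}

\begin{proof}
If $\delta$ is small, the path contains a point $x$ with $v(x)\ge\delta R$. Otherwise, in the limit, the zero set of an element of $\cC_0$ would contain continua from $\p B_1$ to arbitrarily distant points, against Lemma \ref{loops}. Since $v(x)\ge\delta^2|x|$ and $\cC_0$ is compact, $|\nabla v(x)|\le1-\kappa$ for a fixed $\kappa>0$.

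Lift the segment of length $\min(c_\kappa,\kappa/2)$ which starts at $\nabla v(x)$ in the direction $\operatorname{sign}(v_e(x))\,e$. The lift stays in $U\cap B_{d(x)/2}(x)$ and ends at a point where $|v_e|\ge\min(c_\kappa,\kappa/2)$. As $\delta R\le d(x)\le|x|$, the interior $C^{1,\alpha}$ estimate gives the disc.
\end{proof}

\begin{lem}\label{join}
Let $v\in\cC_0$. Every nodal domain of $v_e$ has the origin in its closure, and contains a path which tends to infinity.
\end{lem}

\begin{proof}
By Proposition \ref{unbounded}, each nodal domain contains a disc as in Lemma \ref{fat} for all large $R$. Comparing areas, we see that there are finitely many nodal domains $U_1,\dots,U_m$.

Fix $r>0$. Let $y_i^j\in U_i$ be the centers of these discs for $R=rR_j$, and let $y_i=\lim_jy_i^j/R_j$. By \eqref{recurrent}, each $y_i$ lies in a nodal domain of $v_e$, and $|y_i|\le2r/\delta$. If $y_i$ and $y_l$ were joined by a path in one nodal domain, then so would be $y_i^j$ and $y_l^j$ for large $j$, by interior $C^1$ convergence. Hence $y_1,\dots,y_m$ lie in $m$ distinct nodal domains, that is, one in each. Since $r$ is arbitrary, the first claim follows.

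For the second, Lemma \ref{fat} shows that for each $R$ only finitely many components of $U_i\setminus\overline B_{R/4}$ cross the annulus between $\p B_R$ and $\p B_{R/\delta}$. So we can choose inductively a nested sequence of unbounded components of $U_i\setminus\overline B_k$, $k\to\infty$, and a path through them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $n=3$ and that $u$ is not flat. Take $v\in\cC_0$, a branch point $b$ of $\nabla v$, and a unit vector $e\perp\nabla v(b)$. Near $b$, the set $\{v_e\ne0\}$ consists of at least four sectors with alternating signs. Let $U_1,\dots,U_4$ be the nodal domains containing four consecutive sectors, with signs $+,-,+,-$.

We construct a simple curve $\Sigma\subset U_2\cup\{b\}\cup U_4$ which passes through $b$ from the second sector to the fourth. If $U_2=U_4$ we take it closed. Otherwise, by Lemma \ref{join}, we let both its ends tend to infinity. In either case $\Sigma$ divides the plane into two parts, with $U_1$ in one and $U_3$ in the other. Moreover $\Sigma$ is a closed set which does not contain the origin. So $U_1$ and $U_3$ cannot both have the origin in their closure. This contradicts Lemma \ref{join}.
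\end{proof}

\section{Barriers in four dimensions}

As in the constructions of minimal graphs in \cite{BDG,S2,MY}, our solution will be asymptotic to the cylinder over a singular cone. No symmetry exchanges the two sides of this cone, so the barriers must be matched across it.

\subsection{The operator and the cone.}
Let $M'$ be the upper left $2\times2$ block of a symmetric $4\times4$ matrix $M$. For $\eta,\eps\in(0,1)$ the operator
$$F(M):=\lambda_{\max}(M')+\eps\lambda_{\min}(M')+\eta M_{33}+\eps M_{44}$$
is convex, positively $1$-homogeneous and uniformly elliptic. We put
$$r=|(x_1,x_2)|,\qquad z=x_3/\sqrt\eta,\qquad t=x_4,\qquad\tau=z/r,$$
and identify a function $U(r,z,t)$ with the function $\sqrt\eta\,U$ of $x$. Then
\begin{equation}\label{L}
\begin{split}
\eta^{-1/2}F(D^2U)&=LU+(1-\eps)\big(U_{rr}-U_r/r\big)^+,\\
LU&:=U_r/r+U_{zz}+\eps(U_{rr}+U_{tt}),\\
|\nabla U|^2&=U_z^2+\eta(U_r^2+U_t^2).
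\end{split}
\end{equation}
We shall fix $\eta$ first and take $\eps$ much smaller, so we also allow $\eps=0$ in the computations.

Let $f$ be an even solution of $(1+\eps\tau^2)f''=\tau f'-f$ with $f(0)>0$, and set
$$V(r,z):=rf(\tau).$$
Then $LV=0$. The function $V_r=f-\tau f'$ has logarithmic derivative $\tau/(1+\eps\tau^2)$, so it is positive. Hence $f''<0$ and $V_{rr}=\tau^2f''/r\le0$, which gives $F(D^2V)=0$. For $\eps=0$ we have $f''=-f(0)e^{\tau^2/2}$; this is the self-similar flame profile of \cite{CVa}. So for small $\eps$ the positive zero $\tau_0$ of $f$ lies in $(1,\sqrt2)$. We normalize $f$ by $f'(\tau_0)^2(1+\eta\tau_0^2)=1$, so that $|\nabla V|=1$ where $V=0$ and $r>0$.

A function $r^{-\beta}\chi(\tau)$ is in the kernel of $L$ when
$$L_\beta\chi:=(1+\eps\tau^2)\chi''-\big(1-2\eps(\beta+1)\big)\tau\chi'-\beta\big(1-\eps(\beta+1)\big)\chi=0.$$
Let $\chi_\beta$ be the even solution with $\chi_\beta(0)=1$. Adding $\kappa r^{-\beta}\chi_\beta$ to $V$ changes $|\nabla V|^2$, evaluated on the displaced zero set, by $2\kappa f'(\tau_0)\chi_\beta(\tau_0)B(\beta)r^{-\beta-1}+O(\kappa^2)$, where
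$$B(\beta)=(1+\eta\tau_0^2)\Big(\frac{\chi_\beta'(\tau_0)}{\chi_\beta(\tau_0)}-\frac{\tau_0}{1+\eps\tau_0^2}\Big)+\eta\beta\tau_0.$$

For $\eps=0$ and $\beta>0$, $\chi_\beta$ is positive, and the Riccati equation for $\chi_\beta'/\chi_\beta$ shows that $B$ is strictly increasing. Also $\chi_1=e^{\tau^2/2}$, so $B(1)=\eta\tau_0$. We fix $\eta$ so small that $B(4/5)<0$. Then for all small $\eps$ there is $\gamma$ with
$$\mu:=1+\gamma\in(9/5,2),\qquad B(\gamma)=0,\qquad B(2\gamma\pm1)\ne0,$$
and $\chi_\gamma$, $\chi_{2\gamma\pm1}$ are positive on $[-3,3]$.

\begin{lem}\label{expansion}
There are smooth even functions $\psi_1,\psi_2$ such that
$$w:=t\,r^{-\gamma}\chi_\gamma(\tau)+t^2r^{-2\gamma-1}\psi_1(\tau)+r^{1-2\gamma}\psi_2(\tau)$$
satisfies $Lw=0$ and, when $p=tr^{-\mu}$ and $q=r^{-\gamma}$ are small,
$$|\nabla(V+w)|^2=1+O(|p|^3+q^3)\qquad\text{on }\{V+w=0,\ |\tau|\le2\}.$$
\end{lem}

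\begin{proof}
The condition $Lw=0$ means that $L_{2\gamma+1}\psi_1=0$ and $L_{2\gamma-1}\psi_2=-2\eps\psi_1$. We have
$$V+w=r\,(f+p\chi_\gamma+p^2\psi_1+q^2\psi_2),\qquad w_t=q\,(\chi_\gamma+2p\psi_1).$$
So the value of $|\nabla(V+w)|^2-1$ on the zero set is a smooth function of $(p,q^2)$. It vanishes at the origin, and its coefficient of $p$ is zero because $B(\gamma)=0$. Since $B(2\gamma+1)\ne0$, a suitable multiple $\psi_1$ of $\chi_{2\gamma+1}$ cancels the coefficient of $p^2$. Since $B(2\gamma-1)\ne0$, we can then add a multiple of $\chi_{2\gamma-1}$ to $\psi_2$ and cancel the coefficient of $q^2$.
\end{proof}

We multiply $w$ by a cutoff in $\tau$, equal to $1$ on $[-2,2]$ and to $0$ outside $[-3,3]$, without renaming it.

\subsection{Barriers on each side of the cone.}
The next two functions play the role of the leaves in \cite{HS}. Let
$$b(r)=(1+r^2/100)^{-3/2},\qquad P_\pm(r)=\sqrt{r^2\pm b(r)}.$$
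Then $-0.03\le b'/r<0$, $b''\le0.03$, and $b''<0$ for $r<5$. It follows that
$$P_+P_+'/r<1,\qquad 0\le P_+'<1,\qquad P_+P_+''=1+b''/2-(P_+')^2<1,$$
while $P_-P_-'/r>1$ and $P_-'>1$ where $P_->0$.

For $\eps=0$ we have $V_{zz}(P,z)=-V_r(P,z)/P$ and $V_{rr}\le0$. Also, on the zero set of $V(P(r),z)$, its squared gradient is $1+\eta V_r^2((P')^2-1)$. So by \eqref{L}, for $\eps=0$,
$$V_+:=V(P_+,z)^+$$
satisfies both supersolution inequalities strictly on its support, and $V(P_-,z)^+$ satisfies both subsolution inequalities strictly where $P_->0$.

The latter function is singular where $\sigma(r):=r^2-b(r)$ vanishes. We cover this circle with
$$V^\flat:=\eta^{-1/2}(\sigma+\delta-z^2)^+.$$
Since $\sigma'>2r>1$ on its support, $V^\flat$ also satisfies the strict subsolution inequalities for $\eps=0$. Fix $k$ with $k+1<\tau_0^2k$. If $\delta$ is small, then $V(P_-,z)^+\prec V^\flat$ on $\{\sigma=\delta^3\}$, where the two functions have sizes $\delta^{3/2}$ and $\delta$. Likewise $V^\flat\prec V(P_-,z)^+$ on $\{\sigma=k\delta\}$, where the sizes are $\delta$ and $\delta^{1/2}$. We fix such a $\delta$ and define
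$$V_-:=\begin{cases}V^\flat&\text{if }\sigma\le\delta^3,\\ \max\{V^\flat,V(P_-,z)^+\}&\text{if }\delta^3\le\sigma\le k\delta,\\ V(P_-,z)^+&\text{if }\sigma\ge k\delta.\end{cases}$$
Then $V_-=0$ for $r\le1/2$, and $V_-\prec V^+\prec V_+$. We write $V_\pm^S=SV_\pm(\cdot/S)$ for $S>0$, and $V_\pm^0=V^+$.

\subsection{Global barriers.}
For large constants $R_0$, $K$, $T$ let
$$S=S(r,t):=K\,(T^2+t^2+r^2)^{1/(2\mu)},\qquad R_\pm:=S\,P_\pm(r/S).$$
Let $\zeta$ be a smooth cutoff, equal to $0$ on $[0,R_0]$ and to $1$ on $[2R_0,\infty)$. Define
$$U_\pm:=\begin{cases}V_\pm^S&\text{if }r\le R_0S,\\ \big(V(R_\pm,z)+\zeta(r/S)\,w\big)^+&\text{if }r\ge R_0S.\end{cases}$$

\begin{prop}\label{barriers}
We can choose $R_0$, $\eps>0$, $K$ and $T$, in this order, so that:
\begin{itemize}
\item[$(i)$] $V_+$ and $U_+$ are supersolutions, and $V_-$ and $U_-$ are subsolutions;
\item[$(ii)$] $U_-(\cdot-se_4)\le U_+$ for every $s\ge0$.
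\end{itemize}
\end{prop}

\begin{proof}
In this proof $D$ and $\Delta$ act in the variables $(r,t)$. We have
\begin{equation}\label{S}
0\le rS_r/S\le5/9,\qquad r|DS|+r^2|D^2S|\le CS.
\end{equation}

\emph{The region $r\ge2R_0S$.} Write $R_\pm^2=r^2\pm G$ and $E=G/r^2=(S/r)^2b(r/S)$. Then $E$ is comparable to $(S/r)^5$, and $$r\p_r\log E=(-5+o(1))(1-rS_r/S)\qquad\text{as }r/S\to\infty.$$ So for $R_0$ large, independently of $\eps$, $K$ and $T$,
$$rG_r\le-G/10,\qquad r|DG|+r^2|D^2G|\le CG.$$
With $R=R_\pm$ this gives $\Delta R=O(E/r)$ and
$$\frac{R_r}r-\frac1R=\pm\frac{G_r}{2rR},\qquad |DR|^2-1=\pm\Big(\frac{G_r}r-E\Big)+O(E^2).$$
Since $LV=0$,
$$L[V(R,z)]=V_r\Big(\frac{R_r}r-\frac1R+\eps\Delta R\Big)+\eps V_{rr}\big(|DR|^2-1\big).$$
Hence $\mp L[V(R_\pm,z)]\ge cE/r$ for $|\tau|\le2$ and $\eps$ small. On the zero set of $V(R_\pm,z)$ its squared gradient differs from $1$ by $\eta V_r^2(|DR|^2-1)$, which has the sign $\mp$ and size at least $cE$.

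Now we add $w$. We have $|p|,q\le\theta:=K^{-\mu}(S/r)^\mu$. The value of $L$ does not change, and $U_{rr}<U_r/r$ still holds on the supports. By Lemma \ref{expansion}, the squared gradient on the zero set changes by $O(\theta^3+\theta E)$. Since $3\mu>5$, this is $O(K^{-\mu}E)$. So for $K$ large the inequalities in $(i)$ hold for $U_\pm$ in this region. The same computation with $S\equiv1$ and $w=0$ applies to $V_\pm$ for $r\ge2R_0$.

\emph{The region $r\le2R_0S$.} The supports of $V_\pm$ meet $\{r\le2R_0\}$ in compact sets. So the strict inequalities proved for $\eps=0$ persist there for a small $\eps>0$, which we now fix. After rescaling by the local value of $S$, each smooth piece of $U_\pm$ differs from the corresponding piece of $V_\pm$ by $O(K^{-\mu}+KT^{1/\mu-1})$ in $C^2$. Taking $K$ and then $T$ large proves $(i)$.

\emph{Ordering.} Fix $(r,z)$ and $t'\le t$ with $U_-(r,z,t')>0$. If $r\ge2R_0S$ at both times, then $R_-\le r\le R_+$, and $w_t\ge0$ on $[t',t]$. So $U_-(r,z,t')\le U_+(r,z,t)$. Otherwise $r\le2R_0S$ at one of the two times. There the corresponding function $V_\pm^S$ is separated from $V$ by at least $cr$, with $c$ independent of $K$ and $T$. Since $|\zeta w|\le CK^{-\mu}r$ at both times, $(ii)$ holds for $K$ large.
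\end{proof}

\section{Proof of Theorem \ref{example}}

It is enough to consider $n=4$. For $n>4$ we add variables on which $u$ does not depend, and we add their Laplacian to $F$.

\begin{lem}\label{perron}
There is an entire solution $u$, nondecreasing in $x_4$ and satisfying \eqref{nondeg}, with $U_-\le u\le U_+$.
\end{lem}

\begin{proof}
We use Perron's method, as in \cite{CS}. Let $\cA$ be the class of supersolutions in $\R^4$ which lie above $U_-(\cdot-se_4)$ for all $s\ge0$, and let $u=\inf\cA$. The class contains $U_+$. It is closed under minima and under $v\mapsto v(\cdot+se_4)$ for $s\ge0$. In particular $u$ is nondecreasing in $x_4$.

Given $v\in\cA$ with $v\le U_+$, let $\hat v$ be the largest function below $v$ with $F(D^2\hat v)\ge0$ in $\R^4$. It solves the equation in $\Omega(v)$, and $\Gamma(\hat v)\subset\Gamma(v)$. So $\hat v\in\cA$, and $\hat v$ is $1$-Lipschitz by Lemma \ref{lip}. As $u$ is a locally uniform limit of such functions, it belongs to $\cA$ and solves the equation in $\Omega(u)$.

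Next, let $\psi^+$ be a strict barrier in a ball $B$, with $u\prec\psi^+$ on $\p B$. The functions $U_-(\cdot-se_4)$ vanish near $\overline B$ for large $s$, so by Lemma \ref{slide} they all lie below $\psi^+$. Replacing $u$ by $\min\{u,\psi^+\}$ in $B$ thus gives an element of $\cA$. Hence $u\le\psi^+$ in $B$.

Applied to \eqref{radial}, this gives \eqref{nondeg}. It also shows that $u$ is a subsolution. Indeed, suppose that $\psi^+$ touches $u$ from above at $x_0\in\Gamma(u)$, with $0<|\nabla\psi(x_0)|<1$. For $\kappa$ small and $C$ large, the positive part of $(1+\kappa)\psi-C\psi^2+|x-x_0|^2-\kappa'$ is a barrier as above in a small ball, if $\kappa'>0$ is small enough. It vanishes near $x_0$, a contradiction.
\end{proof}

It remains to show that $\Gamma(u)$ is an entire $C^1$ graph. Where $r/S$ is large, both barriers are close to $V^+$ at scale $r$. So by Theorem \ref{flatness}$(i)$ there is $R_1$ such that
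\begin{equation}\label{outer}
\text{all points of $\Gamma(u)$ with $r\ge R_1S$ are regular.}
\end{equation}

We now look near the axis. Let $a=\pm1$, $at_k\to+\infty$ and $\ell_k=|t_k|^{1/\mu}$, and consider the rescalings of $u$ at $t_ke_4$ by $\ell_k$. The rescaled barriers converge to functions independent of $x_4$, and the limit of the rescalings of $u$ is monotone in $x_4$. Let $W$ be its limit as $x_4\to+\infty$. After changing $t_k$ by $o(|t_k|)$, the rescalings converge to $W$ itself. Thus $W$ is an entire solution in $\R^3$. Outside a large ball it is supported in $\{|\tau|\le2\}$, and there
\begin{equation}\label{asymp}
\big(V+ar^{-\gamma}\chi_\gamma-Cr^{-2\gamma-1}\big)^+\le W\le\big(V+ar^{-\gamma}\chi_\gamma+Cr^{-2\gamma-1}\big)^+.
\end{equation}

\begin{lem}\label{leaf}
If $a=1$ then $W(0)>0$, and if $a=-1$ then $W$ vanishes near $0$. In both cases all points of $\Gamma(W)$ are regular.
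\end{lem}

\begin{proof}
The function $V^+=\lim_{S\to0}V_\pm^S$ is an entire solution. So it is $1$-Lipschitz, and the same holds for $V_+$ because $|P_+'|\le1$. We apply Lemma \ref{slide} in large balls of $\R^3$, where \eqref{asymp} provides the ordering on the boundary. Sliding $V_-^S$ or $V_+^S$ from a large value of $S$ to $S=0$, we obtain
$$V^+\prec W\quad\text{if }a=1,\qquad W\prec V^+\quad\text{if }a=-1.$$
This proves the first claim.

Let $W_\lambda=\lambda W(\cdot/\lambda)$ and $W_0=V^+$. In \eqref{asymp}, this dilation replaces $a$ by $a\lambda^\mu$. Sliding from $\lambda=0$, we find for $\lambda<1$ that $W_\lambda\prec W$ if $a=1$, and $W\prec W_\lambda$ if $a=-1$. In both cases
$$W\prec W_\lambda\qquad\text{whenever }a(\lambda-1)>0.$$
Therefore $a(W-x\cdot\nabla W)$ is a nonnegative function of class $\cP$ in $\Omega(W)$. By \eqref{asymp} and Theorem \ref{flatness}$(i)$, $\Gamma(W)$ is regular and close to $\Gamma(V^+)$ outside a ball. Since its components are unbounded, $\Omega(W)$ is connected. As $W$ is not homogeneous, $a(W-x\cdot\nabla W)>0$ in $\Omega(W)$.

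Fix a large ball $B$. By Lemma \ref{harnack}, $W_\lambda-W\ge c|\lambda-1|$ on $\supp W\cap\p B$, for $\lambda$ as above and close to $1$. Hence $W\prec W_\lambda(\cdot+\xi)$ on $\p B$ for $|\xi|<c|\lambda-1|$. Sliding in $\xi$, we get the same relation in $B$. That is,
$$(x+\xi)/\lambda\in\Omega(W)\qquad\text{for }x\in\supp W\cap B,\quad|\xi|<c|\lambda-1|.$$
Since $0\notin\Gamma(W)$, this is a uniform cone condition near each point of $\Gamma(W)\cap B$. So $\Gamma(W)$ is locally a Lipschitz graph, and Theorem \ref{flatness}$(ii)$ applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Let $t_k^\pm$ be the sequences above for $a=\pm1$. By Lemma \ref{leaf}, \eqref{nondeg} and monotonicity, on each compact subset of $\R^3$ the function $u(\cdot,t)$ vanishes for very negative $t$, and tends to $+\infty$ as $t\to+\infty$. So every vertical line meets $\Gamma(u)$, and $u_4>0$ in $\Omega(u)$ by the strong maximum principle.

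Let $D=\{|x'|<R,\ t_k^-<x_4<t_k^+\}$, with $k$ large and then $R$ large. All points of $\Gamma(u)\cap\p D$ are regular: on the side by \eqref{outer}, and on the two bases by \eqref{outer} and Lemma \ref{leaf}. Thus Lemma \ref{harnack} gives, for small $s>0$,
$$u(\cdot+se_4)-u\ge cs\qquad\text{on }\supp u\cap\p D.$$
We apply Lemma \ref{slide} twice. First we lower the vertical translation from a large value to $s$, and then we add a translation $\xi$ with $|\xi|<cs$. We obtain
$$u\prec u(\cdot+se_4+\xi)\qquad\text{in }D.$$

So $\Gamma(u)$ is a locally Lipschitz graph in the direction $e_4$ over all of $\R^3$. By Theorem \ref{flatness}$(ii)$, this graph is $C^1$ and $u\in C^1(\supp u)$. Since $F$ is convex, $u\in C^2(\Omega(u))$ by the Evans--Krylov theorem \cite{CC}. Finally, the blow-down of $u$ is $V^+$, so $\Gamma(u)$ is not a hyperplane.
\end{proof}

\end{document}
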